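\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{result}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\torus}{{\mathbb{T}^d}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\sheet}{\mathcal{S}}
\newcommand{\layer}{\mathcal{L}}
\newcommand{\de}{\partial}
\newcommand{\vs}{\varsigma}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\order}[1]{\mathcal{O}(#1)}

\begin{document}

\title[Whiskers that fill the stochastic layer]{Whiskers That Fill the Stochastic Layer of the Quasiperiodically Forced Pendulum}
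\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37J40; Secondary 37C29, 37C55, 37D10, 70K43, 70K44}

\begin{abstract}
We prove that the stable and unstable manifolds of the hyperbolic torus of a weakly, quasiperiodically forced pendulum are dense in an open set, for an explicit open class of analytic forcings and every small amplitude $\epsilon$. This set has volume at least $c\,\epsilon\log(1/\epsilon)$, the flow on it is transitive, and it contains no islands. For a smaller open class it is a whole neighbourhood of the torus. For generic analytic forcing with at least two frequencies, such a set exists for amplitudes of positive logarithmic density.

When the actions of the forcing are included, each whisker and a residual set of diffusing orbits are dense in an open subset of the energy surface.
\end{abstract}

\maketitle

\section{Main Concepts and Results}

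\subsection{Background and history}
A small forcing breaks the separatrix of a pendulum into a stable and an unstable manifold, the whiskers, which cross each other. Chirikov \cite{Chirikov} described the outcome as a stochastic layer: a region about as wide as the splitting, through which a single trajectory wanders. With several forcing frequencies, this wandering drives Arnold diffusion \cite{Arnold}. The picture is a local form of the quasi-ergodic hypothesis, which asks for an orbit dense in an energy surface; see \cite{Herman}.

Perturbation theory reaches only a compact piece of each whisker. Stenlund \cite{Stenlund} constructs such pieces uniformly in the limit of rapid forcing, follows them for arbitrarily long times at each order of the perturbation series, and uses this to study their splitting \cite{Stenlund2}. We ask what the whole whisker looks like. Does it fill the layer?

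For periodic forcing there is a well-known obstruction. A generic unfolding of a homoclinic tangency produces intervals of parameters in which, generically, elliptic islands accumulate on the saddle \cite{Duarte,Gorodetski}. Even the positive area of the chaotic set was established only recently for the standard map, at large parameters \cite{OpenAI,Slijepcevic}.

With several frequencies, much is known about diffusion. It was proved for a pendulum coupled to clocks in \cite{Gallavotti,BertiBolle}, for generic analytic \emph{a priori} unstable systems in \cite{ChenLlave}, and in Arnold's original generic analytic setting in the recent preprint \cite{Gulkanov}. These theorems produce orbits that travel between prescribed regions. Orbits with large closures have been built for specially designed smooth Hamiltonians \cite{KS}, and robustly transitive sets have been obtained from partial hyperbolicity \cite{NP,Paradela}. We know of no open class of analytic, nearly integrable systems in which an orbit or a whisker has been shown to be dense in an open set.

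We show that the quasiperiodically forced pendulum provides such a class. The reason is that a homoclinic tangency which unfolds with the phase of the forcing excludes islands, where a tangency under periodic forcing creates them.

\subsection{The model}
Consider a pendulum coupled to $d\geq 2$ clocks,
\begin{equation}\label{eq:H}
\mathcal{H}(I,\phi,A,\psi)=\tfrac12 I^2+g^2\cos\phi+\omega\cdot A-\lambda f(\phi,\psi),
\end{equation}
with $(\phi,I)\in X:=\mathbb{S}^1\times\R$ and $(\psi,A)\in\torus\times\R^d$. This is the isochronous version of the Hamiltonian of \cite{Stenlund}. The vector $\omega$ is Diophantine. The function $f$ belongs to the Banach space $\mathfrak{F}$ of real-analytic functions that are bounded on a fixed complex strip around $\mathbb{S}^1\times\torus$.

We rescale time so that $g=1$, and put $\epsilon:=\lambda g^{-2}>0$. This replaces $\omega$ by $\omega/g$, so rapid forcing means large $\omega$. Writing $\theta$ for the current value of $\psi$,
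\begin{equation}\label{eq:motion}
\ddot\phi=\sin\phi+\epsilon\,\de_\phi f(\phi,\theta),\qquad \dot\theta=\omega,\qquad \dot A=\epsilon\,\de_\psi f(\phi,\theta).
\end{equation}
The first two equations define a flow $F^t$ on $\M:=X\times\torus$. It carries the \emph{fibre} $X\times\{\theta\}$ to the fibre over $\theta+\omega t$, and preserves area. We call $\theta$ the \emph{phase}, and we write $Y_\theta\subset X$ for the fibre of a set $Y\subset\M$.

For $\epsilon=0$ there are two separatrices, $\phi^0_\vs(t)=4\vs\arctan e^t$ with $\vs=\pm$. For small $\epsilon$, the upright position continues to a hyperbolic invariant torus $\T\subset\M$, with whiskers $\W^s$ and $\W^u$. We measure their splitting on the section
\[
\Sigma=\Sigma_+\cup\Sigma_-,\qquad \Sigma_\vs:=\{\phi=\pi,\ \vs I>0\},
\]
using as coordinates the phase and the energy $E:=\tfrac12I^2+\cos\phi-1$. The whiskers first meet $\Sigma_\vs$ along graphs $E=E^{u}_\vs(\theta)$ and $E=E^{s}_\vs(\theta)$. The \emph{splitting function} is
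\begin{equation}\label{eq:Delta}
\Delta_\vs:=E^u_\vs-E^s_\vs=\epsilon M_\vs+\order{\epsilon^2},\qquad M_\vs:=-\omega\cdot\nabla L_\vs,
\end{equation}
where $M_\vs$ is the Melnikov function and $L_\vs$ is the Melnikov potential,
\[
L_\vs(\theta):=\int_{-\infty}^\infty\bigl[f(\phi^0_\vs(t),\theta+\omega t)-f(0,\theta+\omega t)\bigr]\,dt.
\]

In the full phase space, $\T$ is covered by invariant tori $\T_w$, $w\in\R^d$, which are translates of each other in $A$. All energy surfaces are also translates of each other. We let $\E$ be the one containing $\T_0$. It is diffeomorphic to $\M\times\omega^\perp$, and it contains $\T_w$ exactly when $w\in\omega^\perp$.

\subsection{Main theorems}
Our hypotheses concern the shape of the sets where the splitting function has a given sign. Functions on $\torus$ will be regarded as periodic functions on $\R^d$.

\begin{definition}\label{def:fold}
A point $\theta\in\R^d$ is \emph{enclosed} by a set $Y\subset\R^d$ if there is a path in $Y$ from $\theta-t'\omega$ to $\theta+t''\omega$ for some $t',t''>0$.

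A continuous function $h$ \emph{folds} if some $\theta$ with $h(\theta)\neq0$ is enclosed by the set where $h$ has the opposite sign. A function $h$ on $\torus$ \emph{percolates} if every point is enclosed both by $\{h>0\}$ and by $\{h<0\}$.
\end{definition}

Both properties are open in the uniform norm. A function folds as soon as $t\mapsto h(\theta+\omega t)$ has a double zero at a point where $\nabla h\neq0$; see Lemma~\ref{lem:fold}. For $h=\Delta_\vs$, this is a quadratic tangency of the whiskers within a fibre, which unfolds as the phase varies.

\begin{definition}\label{def:filled}
A nonempty open invariant set $\layer\subset\M$ is \emph{filled} if
\begin{enumerate}
\item each of $\W^s$ and $\W^u$ is dense in $\layer$,
\item the flow on $\layer$ is topologically transitive, and
\item no almost periodic solution meets $\layer$, other than those on $\T$.
\end{enumerate}
\end{definition}

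A filled set therefore contains no elliptic island and no KAM torus of any dimension, apart possibly from $\T$.

\begin{result}[Filling the layer]\label{thm:exact}
There is $\epsilon_0>0$, depending on $f$ but not on $\omega$, with the following property. Let $0<\epsilon\leq\epsilon_0$, and suppose that $\Delta_+$ and $\Delta_-$ both change sign.
\begin{itemize}
\item[(a)] If one of them folds, there is a filled set.
\item[(b)] If both percolate, $\T$ has a filled neighbourhood.
\end{itemize}
\end{result}

Since $\epsilon_0$ does not depend on $\omega$, the criterion applies also to rapid forcing, where the splitting is exponentially small. For fixed $\omega$ it can be checked at first order.

\begin{result}[Melnikov criterion]\label{thm:melnikov}
Suppose that neither $M_+$ nor $M_-$ vanishes identically, and that one of them folds. Then there are $c,\epsilon_1>0$ such that, for every $0<\epsilon<\epsilon_1$, there is a filled set of volume at least $c\,\epsilon\log(1/\epsilon)$.

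If both $M_+$ and $M_-$ percolate, this set can be chosen to be a neighbourhood of $\T$ containing all points of $\Sigma_\pm$ with $\abs{E-E^u_\pm(\theta)}<c\,\epsilon$. The same $c$ and $\epsilon_1$ serve for all forcings in a neighbourhood of $f$.
\end{result}

The order $\epsilon\log(1/\epsilon)$ is the one that Chirikov's picture predicts for the whole layer.

\begin{example}\label{ex:arnold}
Take $f=(1-\cos\phi)\sum_jf_j\cos\psi_j$, a perturbation of Arnold's type. Then
\[
\ddot\phi=\Bigl(1+\epsilon\sum_{j=1}^d f_j\cos\theta_j\Bigr)\sin\phi,\qquad M_\pm=\sum_{j=1}^d m_j\sin\theta_j,
\]
with $m_j=2\pi f_j\omega_j^2/\sinh(\pi\omega_j/2)$. If $d\geq3$ and $\abs{m_j}<\sum_{i\neq j}\abs{m_i}$ for every $j$, then $M_\pm$ percolate. If $d=2$ and $(m_1^2-m_2^2)(\omega_1^2m_1^2-\omega_2^2m_2^2)<0$, then they fold.
\end{example}

\begin{remark}
Under periodic forcing, a transversal homoclinic orbit makes periodic orbits accumulate on the saddle, by the Birkhoff--Smale theorem. In case (b) the torus $\T$ has homoclinic orbits, yet it is isolated from all other quasiperiodic motions.
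\end{remark}

When $M_\pm$ do not fold, tangencies still occur after a second swing of the pendulum. Say that a set $\mathcal{P}$ of amplitudes has \emph{positive logarithmic density} if $\{t>0: e^{-t}\in\mathcal{P}\}$ has positive lower density.

\begin{result}[Generic forcing]\label{thm:generic}
For every $f$ in an open and dense subset of $\mathfrak{F}$, there are $c>0$ and an open set $\mathcal{P}$ of positive logarithmic density such that, for each $\epsilon\in\mathcal{P}$, there is a filled set of volume at least $c\,\epsilon\log(1/\epsilon)$. The same $c$ and $\mathcal{P}$ serve for all forcings in a neighbourhood of $f$.
\end{result}

Finally we restore the actions. If $\layer\subset\M$, let $\widehat\layer\simeq\layer\times\omega^\perp$ be its preimage in $\E$.

\begin{result}[Dense diffusing orbits]\label{thm:diffusion}
Suppose that $L_+$ has a nondegenerate local extremum, which holds for an open and dense set of $f$. For all small $\epsilon$ and every filled set $\layer$, the Hamiltonian flow on the open subset $\widehat\layer$ of the energy surface is topologically transitive. A residual set of its points have dense forward orbits. Moreover, the stable and the unstable whisker of each single torus $\T_w\subset\E$ are both dense in $\widehat\layer$.
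\end{result}

The whiskers in question have dimension $d+1$, and $\E$ has dimension $2d+1$. Theorems~\ref{thm:melnikov} and~\ref{thm:diffusion} together prove the quasi-ergodic hypothesis within the layer, for an open set of analytic perturbations and all small $\epsilon$. Example~\ref{ex:arnold} qualifies whenever all $f_j\neq0$.

\begin{remark}
We do not prove ergodicity with respect to volume, and Theorem~\ref{thm:generic} does not cover every small $\epsilon$. The proofs need the phases to rotate rigidly, so they do not apply to the anisochronous rotators of \cite{Stenlund}.
\end{remark}

\subsection{Strategy}
Suppose that an open set avoids the whiskers. Its orbit cuts the fibres into islands. Because area is preserved and the rotation is minimal, these islands cannot be born, die, split or merge as the phase varies. Each of them can therefore be followed over all of $\R^d$, in directions transversal to $\omega$ as well as along it. We prove this in Section~\ref{sec:sheets}.

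On the other hand, an island cannot cross a whisker. If it lies in a lobe between $\W^s$ and $\W^u$, and the lobe shrinks to nothing as the phase moves, we have a contradiction. Section~\ref{sec:long} develops this observation into a statement about every island that comes close to $\T$. Theorems~\ref{thm:exact}--\ref{thm:generic} follow in Section~\ref{sec:proofs}, and Theorem~\ref{thm:diffusion} in Section~\ref{sec:diffusion}.

Several ingredients have precedents. The invariant open tubes of J\"ager, Keller and Stark \cite{JK,JS}, for forced circle maps, are the closest analogue that we know of the structure found in Section~\ref{sec:sheets}. The dependence of lobes on the phase was studied in \cite{BLW}. Lemma~\ref{lem:closures} adapts a cross-cut argument for surface maps that goes back to Mather \cite{Mather}. Lemma~\ref{lem:passage} is a coarse form of Chirikov's separatrix map, and Section~\ref{sec:diffusion} combines our density statement with Arnold's transition chains.

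\section{Whiskers and Passages}\label{sec:passages}

\subsection{Standard facts}
The following statements come from the stable manifold theorem for normally hyperbolic tori \cite{HPS}. They involve no small denominators. They use only the uniform smallness in time of the force $\epsilon\,\de_\phi f$ and of its $\phi$-derivatives. Hence they hold for $\epsilon\leq\epsilon_0$, with $\epsilon_0$ and all constants independent of $\omega$ and locally uniform in $f$.

The torus $\T$ is a smooth graph $\phi=\Phi_0(\theta)$, $I=\omega\cdot\nabla\Phi_0(\theta)$, of size $\order{\epsilon}$. It has a neighbourhood
\[
\N=\{\abs u<\rho_0,\ \abs s<\rho_0\}\times\torus
\]
with fibre coordinates $(u,s)$ in which the local unstable and stable whiskers are $\{s=0\}$ and $\{u=0\}$. These coordinates are $\order{\epsilon}$-close in $C^2(X)$ to those for $\epsilon=0$, and
\begin{equation}\label{eq:local}
\dot u=\bigl(1+\order{\epsilon+\abs u+\abs s}\bigr)u,\qquad \dot s=-\bigl(1+\order{\epsilon+\abs u+\abs s}\bigr)s.
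\end{equation}
Here $\rho_0$ is small and fixed.

The solutions $\phi^u_\vs(t,\theta)$, $t\leq0$, and $\phi^s_\vs(t,\theta)$, $t\geq0$, which start from the graphs $E^{u}_\vs$ and $E^s_\vs$, satisfy
\begin{equation}\label{eq:whisker}
\phi^{u,s}_\vs(t,\theta)-\Phi_0(\theta+\omega t)=\phi^0_\vs(t)+\order{\epsilon e^{-\abs t/2}}.
\end{equation}
The same estimate holds for the first derivatives in $\theta$.

We also use a theorem of Chierchia and Zehnder \cite{CZ}. For Diophantine $\omega$ and analytic $f$, the flow $F^t$ has invariant tori which are graphs of $I$ over $\mathbb{S}^1\times\torus$ and lie at arbitrarily large positive, and arbitrarily large negative, velocities. Consequently the open invariant set
\[
\M_0:=\bigcup_{t\in\R}F^t\{\abs I<3\}
\]
is bounded. It contains both whiskers.

\subsection{The actions}
Put $\mathcal{D}:=\omega\cdot\nabla$, so that $\mathcal{D}^2\Phi_0=\sin\Phi_0+\epsilon\,\de_\phi f(\Phi_0,\theta)$. Then
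\[
\epsilon\int_\torus\de_\psi f(\Phi_0,\theta)\,d\theta=-\int_\torus(\mathcal{D}^2\Phi_0-\sin\Phi_0)\nabla\Phi_0\,d\theta=0.
\]
Since $\omega$ is Diophantine, the equation $\mathcal{D}A_0=\epsilon\,\de_\psi f(\Phi_0,\theta)$ has a smooth solution. Set $\tilde A:=A-A_0(\theta)$, and let $\T_w$ be the torus over $\T$ on which $\tilde A=w$. The energy of $\T_w$ is $\omega\cdot w$ plus a constant. In $\N$ we have
\begin{equation}\label{eq:Adot}
\abs{d\tilde A/dt}\leq C(\abs u+\abs s).
\end{equation}

Let $J_\vs(\theta)$ be the sum of the increments of $\tilde A$ along $\phi^u_\vs(\cdot,\theta)$ and along $\phi^s_\vs(\cdot,\theta)$. By \eqref{eq:whisker} and conservation of energy,
\begin{equation}\label{eq:J}
J_\vs=\epsilon\nabla L_\vs+\order{\epsilon^2}\quad\text{in }C^1,\qquad \Delta_\vs=-\omega\cdot J_\vs.
\end{equation}
This gives \eqref{eq:Delta}. A zero $\theta$ of $\Delta_\vs$ corresponds to an orbit that leaves $\T_w$ and arrives at $\T_{w+J_\vs(\theta)}$.

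\subsection{Passages near the torus}
On $\Sigma_\vs$, we measure the distances to the two whiskers by
\begin{equation}\label{eq:ab}
a:=E-E^u_\vs(\theta),\qquad b:=E-E^s_\vs(\theta)=a+\Delta_\vs(\theta).
\end{equation}
Let $\N^\circ:=\N\cap\{us\neq0\}$. The orbit of a point $z\in\N^\circ$ last crossed $\Sigma$ at a time $-t_-(z)<0$, and next crosses it at a time $t_+(z)>0$. The orbit segment between these crossings is a \emph{passage}. Its endpoints are its \emph{entry} and its \emph{exit}, and its duration is $\tau=t_-+t_+$.

The crossings are transversal, so $t_\pm$ are continuous on $\N^\circ$. The signs of $s$ and $u$ determine which of $\Sigma_\pm$ contain the entry and the exit. Flight times between $\Sigma$ and $\N$ are bounded, so we can fix $T_0$ with two properties:
\begin{itemize}
\item if $t_\pm(z)\geq T_0$ for both signs, then $\abs u,\abs s\leq\rho_0/2$ at $z$;
\item the midpoint of a passage of duration at least $2T_0$ lies in $\N^\circ$.
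\end{itemize}
There is also $b_0>0$ such that every point of $\Sigma$ with $0<\abs b\leq b_0$ is an entry, and every point with $0<\abs a\leq b_0$ is an exit. We take $\epsilon_0$ so small that $\abs{\Delta_\pm}\leq b_0/2$.

\begin{lemma}[Passages]\label{lem:passage}
Consider a passage of duration $\tau$. Let $b$ be evaluated at its entry and $a$ at its exit. Then $a$ and $b$ have the same sign. If they are positive, the entry and the exit lie on the same $\Sigma_\vs$. Moreover,
\begin{equation}\label{eq:passage}
\Bigl|\log\frac{32}{\abs b}-\tau\Bigr|+\Bigl|\log\frac{32}{\abs a}-\tau\Bigr|\leq C_0\,\epsilon\tau+e.
\end{equation}
Here $e\leq C_0$, the constant $C_0$ is independent of $\omega$, and $e\to0$ uniformly as $\epsilon\to0$ and $\tau\to\infty$.
\end{lemma}

From now on $C_0\epsilon_0\leq\frac12$.

\begin{lemma}[Inclination]\label{lem:inclination}
Let $\U\subset\E$ be an open set that meets $\W^s(\T_w)$.
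\begin{itemize}
\item[(i)] The closure of the forward orbit of $\U$ contains $\W^u(\T_w)$.
\item[(ii)] If $\Delta_\vs(\theta_*)=0$ and $\omega\cdot\nabla\Delta_\vs(\theta_*)\neq0$, then $\U$ meets $\W^s(\T_{w'})$ for values of $w'$ arbitrarily close to $w+J_\vs(\theta_*)$.
\end{itemize}
\end{lemma}

\subsection{Proofs of Lemmata~\ref{lem:passage} and~\ref{lem:inclination}}

\begin{proof}[Proof of Lemma~\ref{lem:passage}]
Fix $0<\rho\leq\rho_0$. Every passage meets the box $\abs u,\abs s<\rho$ if $\rho=\rho_0$, and every sufficiently long one does if $\rho<\rho_0$. It enters the box at a point $(u_1,\pm\rho)$ and leaves, a time $t_1$ later, at a point $(\pm\rho,s_1)$. By \eqref{eq:local}, $\abs u$ grows and $\abs s$ decays at an exponential rate of at least $\frac12$. The integral of $\abs u+\abs s$ over this time is thus at most $4\rho$. Integrating \eqref{eq:local},
\[
\log\frac{\rho}{\abs{u_1}}=t_1+\order{\epsilon t_1+\rho},\qquad \log\frac{\rho}{\abs{s_1}}=t_1+\order{\epsilon t_1+\rho}.
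\]

For each initial phase, the flight from $\Sigma$ to the box defines a map $b\mapsto u_1$. It fixes $0$, and it is $C^1$-close to the corresponding map for $\epsilon=0$, whose derivative does not vanish. Hence $u_1/b$ is bounded away from zero and infinity, and has the same sign as for $\epsilon=0$. As $\epsilon\to0$ and $\tau\to\infty$, this ratio and the flight time converge to their values on the unperturbed separatrix. The same holds for $s_1/a$ and the flight from the box to $\Sigma$.

The statements on signs now follow from the case $\epsilon=0$. Taking $\rho=\rho_0$ gives \eqref{eq:passage} with bounded $e$. For general $\rho$, each of $\log(1/\abs b)-\tau$ and $\log(1/\abs a)-\tau$ differs from a constant depending only on $\rho$ by $\order{\epsilon\tau+\rho}+o(1)$. For the free pendulum, $a=b=E$ and $\tau=\log(32/\abs E)+o(1)$. Both constants are therefore $-\log32+\order{\rho}$. Since $\rho$ is arbitrary, $e\to0$.
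\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inclination}]
After flowing forward, we may suppose that $\U$ contains a point $p\in\W^s(\T_w)$ over $(0,s_1,\theta_1)\in\N$, with $s_1\neq0$. For small $u\neq0$, it also contains a point $p_u$ over $(u,s_1,\theta_1)$, depending continuously on $u$ and tending to $p$. The exit of $p_u$ has phase $\theta_1+t(u)\omega$. The function $t(u)$ is continuous and tends to infinity as $u\to0$, and $a\to0$ at the exit. Both $\Sigma_+$ and $\Sigma_-$ are reached, according to the sign of $u$.

As $u\to0$, the first part of this orbit approaches the forward orbit of $p$. Its last part approaches the unstable orbit with the same exit phase. By \eqref{eq:local} and \eqref{eq:Adot}, the change of $\tilde A$ in between is uniformly small once these two parts are taken long. The exit of $p_u$ is thus $o(1)$-close to the point of $\W^u(\T_w)$ with $a=0$ and the same phase.

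The phases $\theta_1+t\omega$, $t\to\infty$, accumulate everywhere. So all points of $\W^u(\T_w)$ with $a=0$ are limits of points of the orbit of $\U$ at times tending to infinity. The set of such limits is closed and invariant, which proves (i).

For (ii), take any small neighbourhood of $\theta_*$. There are $\kappa'>0$ and arbitrarily late time intervals during which $\theta_1+t\omega$ stays in that neighbourhood while $\Delta_\vs$ goes from one of the values $\pm\kappa'$ to the other. By \eqref{eq:ab}, $b$ then vanishes at the exit of some $p_u$. This $p_u$ belongs to $\W^s(\T_{w'})$, with $w'$ as close to $w+J_\vs(\theta_*)$ as we wish.
\end{proof}

\section{Islands Extend Over All Phases}\label{sec:sheets}
In this section and the next, $\Delta_+$ and $\Delta_-$ are assumed to change sign. Let $K$ be the closure of $\W^s\cup\W^u$. We call a point of $\M$ \emph{free} if it lies in $\M_0\setminus K$, or in the orbit closure of an almost periodic solution that is not on $\T$.

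The set of free points is invariant and disjoint from the whiskers. Indeed, the closure of an almost periodic orbit is a minimal set. If it meets a whisker, it meets $\T$ and so equals $\T$.

\subsection{Sheets}
We now lift the phase to $\R^d$, and keep the same names for the lifted objects.

\begin{definition}
A \emph{sheet} is a subset $\sheet\subset X\times\R^d$ whose projection to $\R^d$ is an open map with nonempty connected fibres $\sheet_\theta$.
\end{definition}

An open surjection with connected fibres onto a connected space has a connected domain. Openness survives pulling back. Hence, if $\Gamma$ is connected and $\gamma:\Gamma\to\R^d$ is continuous, then
\begin{equation}\label{eq:connected}
\{(\xi,x)\in\Gamma\times X: x\in\sheet_{\gamma(\xi)}\}\quad\text{is connected.}
\end{equation}

\begin{lemma}[Islands form sheets]\label{lem:sheets}
Every free point lies on a sheet that consists of free points.
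\end{lemma}

\begin{lemma}[The whiskers have the same closure]\label{lem:closures}
$\overline{\W^s}=\overline{\W^u}=K$.
\end{lemma}

We postpone the proofs, and first record how free points enter the main theorems.

\begin{proposition}\label{prop:filled}
A nonempty open invariant set $\layer\subset\M_0$ without free points is filled.
\end{proposition}

\begin{proof}
Property (3) of Definition~\ref{def:filled} is immediate. Since $\layer\subset K$, property (1) follows from Lemma~\ref{lem:closures}. If $U_1,U_2\subset\layer$ are nonempty and open, then $U_1$ meets $\W^s$ and $U_2$ meets $\W^u$. Lemma~\ref{lem:inclination}(i), applied to the preimage of $U_1$ in $\E$, shows that the forward orbit of $U_1$ meets $U_2$.
\end{proof}

\subsection{Proofs of Lemmata~\ref{lem:sheets} and~\ref{lem:closures}}
We write $\abs{Y}$ for the area of $Y\subset X$. A connected open set of finite area contains compact connected subsets of area arbitrarily close to its own.

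\begin{proof}[Proof of Lemma~\ref{lem:sheets}]
Consider first the bounded open invariant set $U:=\M_0\setminus K$. Let $\mu_1(\theta)\geq\mu_2(\theta)\geq\cdots$ be the areas of the components of $U_\theta$, followed by zeros if there are finitely many. Put $S_k:=\mu_1+\dots+\mu_k$.

The function $S_k$ is invariant under translations by $t\omega$. It is also lower semicontinuous. To see this, take compact connected subsets that nearly exhaust the $k$ largest components of $U_\theta$. They remain in $U_{\theta'}$ for $\theta'$ near $\theta$, and there they lie in at most $k$ components. Each set $\{S_k>c\}$ is thus open and invariant. By minimality it is empty or all of $\torus$. So $S_k$ is constant, and \emph{the numbers $\mu_k$ do not depend on $\theta$}.

Fix a value $\mu>0$ in this list, and let $n$ be the last index with $\mu_n=\mu$. Choose $\zeta>0$ smaller than $\mu/n$ and smaller than every positive difference between the numbers $\mu_1,\dots,\mu_{n+1}$. Given $\theta_0$, take compact connected sets $C_1,\dots,C_n$ in the $n$ largest components of $U_{\theta_0}$, with $\abs{C_k}>\mu_k-\zeta$. Take a ball $V$ around $\theta_0$ such that $C_k\times V\subset U$ for all $k$. For $\theta\in V$, let $D_k(\theta)$ be the component of $U_\theta$ that contains $C_k$.

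These $n$ components are distinct. Otherwise the sets $C_k$ would lie in at most $n-1$ components, giving $S_{n-1}>S_n-n\zeta$, which is false. By the choice of $\zeta$, $\abs{D_k(\theta)}\geq\mu_k$. These areas add up to at most $S_n$, so equality holds for each $k$. Furthermore, each set $\{(x,\theta):\theta\in V,\ x\in D_k(\theta)\}$ is open, because a path from $x$ to $C_k$ in $D_k(\theta)$ remains in the nearby fibres of $U$.

It follows that the fibre components of area $\mu$ are the points of a finite covering space of $\torus$. Over $\R^d$ this covering is trivial. Each of its global sections sweeps out an open subset of the lift of $U$ with exactly one component in every fibre. This is a sheet. Since $\mu$ was arbitrary, these sheets cover the lift of $U$.

Next, let $z=(x_0,\theta_0)$ lie in the closure $G$ of an almost periodic orbit. Then $G$ is a compact abelian group with identity $z$, and the phase minus $\theta_0$ is a continuous homomorphism of $G$ onto $\torus$. Its dual embeds $\Z^d$ in the discrete group $\widehat G$. Since $\R^d$ is divisible, the inclusion $\Z^d\subset\R^d$ extends to a homomorphism $\widehat G\to\R^d$. Dualizing again, we obtain a continuous homomorphism $\R^d\to G$ that lifts the covering $\R^d\to\torus$. It yields a continuous graph over $\R^d$, passing through $z$ and contained in the lift of $G$. This graph is a sheet.
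\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:closures}]
Let $K^s:=\overline{\W^s}$ and $U:=\M_0\setminus K^s$. We show that $U$ does not meet $\W^u$. The other inclusion follows by reversing time.

Each fibre $K^s_\theta$ is compact and connected. Indeed, any of its points is a limit of points of $\W^s_{\theta_n}$ with $\theta_n\to\theta$. These points are joined to $\T$ by arcs in $\W^s_{\theta_n}$. A Hausdorff limit of the arcs is a continuum in $K^s_\theta$ that joins the given point to the point $\T_\theta$.

Suppose that $U$ meets $\W^u$. Flowing backward, we find a point $(u_0,0,\theta_*)\in U\cap\N$ with $\abs{u_0}$ arbitrarily small, say $u_0>0$. By minimality, the zeros of $\Delta_\pm$ occur with uniformly bounded gaps along every line parallel to $\omega$. Also, the exit time of $(u,0,\theta)$ tends to infinity as $u\to0$, uniformly in $\theta$. So, if $u_0$ is small, every fibre has a point of $\W^s$ on the segment $\{2u_0<u\leq\rho_0/2,\ s=0\}$.

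Choose a square $Q=\{\abs{u-u_0}\leq\zeta,\ \abs s\leq\zeta\}$, with $\zeta<u_0$, and a ball $V\ni\theta_*$ such that $Q\times V\subset U$. For $\theta\in V$, let $\alpha(\theta)$ be the component of $\{s=0\}\setminus K^s_\theta$ that contains $u_0$. It is an interval whose two endpoints lie in $K^s_\theta$.

Compactify $X$ to a sphere. The component of the complement of $K^s_\theta$ that contains $\alpha(\theta)$ is simply connected, and $\alpha(\theta)$ is a cross-cut in it. A cross-cut divides a simply connected domain into exactly two components, and lies on the boundary of both \cite[Section~2.4]{Pommerenke}. Therefore the halves $Q^\pm:=Q\cap\{\pm s>0\}$ lie in different components of $U_\theta\setminus\alpha(\theta)$. Their areas are at least some $\mu>0$, independent of $\theta\in V$.

Take $t_n\to\infty$ with $\theta_*+t_n\omega\in V$, and carry this configuration back by the time $t_n$ to the fibre over $\theta_*$. We obtain a component $D_n$ of $U_{\theta_*}$ containing an arc $\alpha_n$ and two connected sets $Q_n^\pm$. These two sets have area at least $\mu$ and lie in different components of $D_n\setminus\alpha_n$. By \eqref{eq:local}, the arcs $\alpha_n$ shrink to the point $\T_{\theta_*}$, which is not in $U_{\theta_*}$.

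Only finitely many components have area at least $\mu$, so we may assume that all $D_n$ equal one component $D$. Choose a compact connected set $C\subset D$ with $\abs{D\setminus C}<\mu$. It meets both $Q_n^+$ and $Q_n^-$, and it misses $\alpha_n$ for large $n$. Then $Q_n^+\cup C\cup Q_n^-$ is a connected subset of $D\setminus\alpha_n$, a contradiction.
\end{proof}

\section{Long Passages---Trapping a Sheet}\label{sec:long}
Since $\Delta_\pm$ change sign, minimality and compactness provide $\kappa,r,\ell>0$ with the following property.
\begin{itemize}
\item[\bf(P)] For all signs $\sigma$ and $\vs$, every $\theta\in\R^d$, and every open time interval of length $\ell$, there is a time $t$ in that interval such that $\sigma\Delta_\vs>\kappa$ on the ball of radius $r$ around $\theta+t\omega$.
\end{itemize}
Given $0<\delta\leq\kappa$ and a positive integer $N$, put
\begin{equation}\label{eq:eta}
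\begin{split}
\tau_\delta&:=\frac{\log(32/\delta)+C_0}{1-C_0\epsilon},\\
\eta&:=32\exp\bigl[-(1+C_0\epsilon)(\tau_\delta+2T_0+2N\ell)-C_0\bigr].
\end{split}
\end{equation}
Note that $\eta\leq\delta\leq b_0/2$. By Lemma~\ref{lem:passage},
\begin{align}
\tau\geq\tau_\delta\quad&\Longrightarrow\quad \abs b\leq\delta\text{ at the entry and }\abs a\leq\delta\text{ at the exit},\label{eq:deep1}\\
\abs a<\eta\text{ at the exit}\quad&\Longrightarrow\quad \tau\geq\tau_\delta+2T_0+2N\ell.\label{eq:deep2}
\end{align}

A free point $p\in\Sigma$ with $\abs a\leq\delta$ has $0<\abs b\leq b_0$, so it is the entry of a passage. Its \emph{itinerary} is the pair formed by the sign of $b$ at $p$ and the sign of $b$ at the exit of that passage. Neither value of $b$ vanishes, so the itinerary is locally constant on such points.

\begin{proposition}\label{prop:main}
Let $p\in\Sigma_\vs$ be a free point with phase $\theta_*$ and $\abs{a(p)}<\eta$. Let $\beta$ be a path in $\R^d$, of length less than $Nr$, from $\theta_*-t'\omega$ to $\theta_*+t''\omega$, where $t',t''>0$. Then there is a free point $p'\in\Sigma_\vs$ whose phase lies on $\beta$, which satisfies $\abs{a(p')}\leq\delta$, and which has the same itinerary as $p$.
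\end{proposition}

The point $p$ is the exit of a long passage, and we shall follow the sheet through the midpoint of that passage. The difficulty is that the passage might become short as the phase moves. The following lemma prevents this. It uses $\W^s$ to trap the exit time and $\W^u$ to trap the entry time.

\begin{lemma}[Trapping]\label{lem:trap}
Let $\sheet$ be a sheet of free points, and let $z_1\in\sheet\cap\N^\circ$ have phase $\theta_1$. Suppose that
\[
t_\pm(z_1)\geq T_0+\tfrac12\tau_\delta+\ell.
\]
Then every point $z\in\sheet$ whose phase $\theta$ satisfies $\abs{\theta-\theta_1}<r$ lies in $\N^\circ$, and $\abs{t_\pm(z)-t_\pm(z_1)}<\ell$.
\end{lemma}

\begin{proof}
Let the entry and the exit of $z_1$ lie on $\Sigma_{\vs_-}$ and $\Sigma_{\vs_+}$. Let $\sigma_-$ be the sign of $a$ at the entry, and $\sigma_+$ the sign of $b$ at the exit. Write $B$ for the ball of radius $r$ around $\theta_1$. By (P), there are times
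\[
t_\pm(z_1)-\ell<t_\pm'<t_\pm(z_1)<t_\pm''<t_\pm(z_1)+\ell
\]
such that
\begin{equation}\label{eq:plugs}
\begin{split}
\sigma_+\Delta_{\vs_+}&<-\kappa\quad\text{on $B+t_+'\omega$ and on $B+t_+''\omega$},\\
\sigma_-\Delta_{\vs_-}&>\kappa\phantom{-}\quad\text{on $B-t_-'\omega$ and on $B-t_-''\omega$}.
\end{split}
\end{equation}

Let $\sheet_B$ be the part of $\sheet$ over $B$. It is connected by \eqref{eq:connected}. Let $Z$ be the set of points of $\sheet_B\cap\N^\circ$ that have the same four signs $\vs_\pm,\sigma_\pm$ as $z_1$ and satisfy
\begin{equation}\label{eq:box}
t_\pm'\leq t_\pm\leq t_\pm''.
\end{equation}
The four signs are locally constant on the free points of $\N^\circ$, since $a$ and $b$ do not vanish along free orbits.

The set $Z$ is closed in $\sheet_B$. Indeed, $t_\pm\geq T_0$ on $Z$, so a limit point of $Z$ lies in $\N$. If it belongs to $\sheet_B$, it is free and hence lies in $\N^\circ$, where $t_\pm$ are continuous.

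To see that $Z$ is also open, we show that the inequalities \eqref{eq:box} are strict on $Z$. Let $z\in Z$ have phase $\theta$. Its passage lasts at least $\tau_\delta$, so \eqref{eq:deep1} applies. Suppose that $t_+(z)$ equals $t_+'$ or $t_+''$. Then at the exit, by \eqref{eq:ab} and \eqref{eq:plugs},
\[
\sigma_+b=\sigma_+a+\sigma_+\Delta_{\vs_+}\bigl(\theta+t_+(z)\omega\bigr)<\delta-\kappa\leq0.
\]
This contradicts the definition of $Z$. If $t_-(z)$ equals $t_-'$ or $t_-''$, then at the entry
\[
\sigma_-a=\sigma_-b-\sigma_-\Delta_{\vs_-}\bigl(\theta-t_-(z)\omega\bigr)<\delta-\kappa\leq0,
\]
which is again a contradiction.

Since $z_1\in Z$, we conclude that $Z=\sheet_B$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Being free, $p$ has $a\neq0$, so it is the exit of a passage. Let $\tau$ be the duration of this passage and $z_0\in\N^\circ$ its midpoint. We lift $z_0$ so that its phase is $\theta_0:=\theta_*-\frac12\tau\omega$. By \eqref{eq:deep2},
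\[
t_\pm(z_0)\geq T_0+\tfrac12\tau_\delta+N\ell.
\]
Let $\sheet$ be a sheet of free points through $z_0$, given by Lemma~\ref{lem:sheets}.

Decompose the path as
\[
\beta(\xi)=\gamma(\xi)+y(\xi)\,\omega,\qquad \gamma(\xi)\in\theta_0+\omega^\perp,\quad \xi\in[0,1].
\]
Then $\gamma$ is a loop based at $\theta_0$, of length less than $Nr$, and
\begin{equation}\label{eq:ends}
y(0)<t_+(z_0)<y(1).
\end{equation}

Cut $\gamma$ into $N$ arcs of length less than $r$. Apply Lemma~\ref{lem:trap} along them in turn, starting from $z_0$ and restarting each time from any point of $\sheet$ over the end of the previous arc. Each step lowers $t_\pm$ by less than $\ell$. Thus all points of $\sheet$ over $\gamma$ lie in $\N^\circ$ and have $t_\pm\geq T_0+\frac12\tau_\delta$. By \eqref{eq:deep1}, their exits have $\abs a\leq\delta$.

The set
\[
\mathcal{Z}:=\{(\xi,z):\xi\in[0,1],\ z\in\sheet\text{ has phase }\gamma(\xi)\}
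\]
is connected by \eqref{eq:connected}. The component of $\Sigma$ containing the exit of $z$, and the itinerary of this exit, are locally constant on $\mathcal{Z}$. They are therefore the same as for $p$.

Both $(0,z_0)$ and $(1,z_0)$ belong to $\mathcal{Z}$. By \eqref{eq:ends}, the continuous function $t_+(z)-y(\xi)$ has opposite signs at these two points. It thus vanishes at some $(\xi,z)\in\mathcal{Z}$. The exit $p'$ of this $z$ has phase $\gamma(\xi)+y(\xi)\omega=\beta(\xi)$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:exact}, \ref{thm:melnikov} and~\ref{thm:generic}}\label{sec:proofs}
Enclosing paths lie in open sets, so we may take them to be polygonal. A small translate of a path enclosing $\theta$ encloses the corresponding translate of $\theta$.

\subsection{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
(a) Say $\Delta_\vs(\theta_*)>0$ and $\theta_*$ is enclosed by a path $\beta$ in $\{\Delta_\vs<0\}$. The case of opposite signs is identical. Choose $0<\delta\leq\kappa$ and a ball $V\ni\theta_*$ such that $\Delta_\vs>\delta$ on $V$, and $\Delta_\vs<-\delta$ on each translate $\beta+(\theta-\theta_*)$ with $\theta\in V$. Choose $N$ so that $\beta$ is shorter than $Nr$. Put
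\begin{equation}\label{eq:Y}
Y:=\{p\in\Sigma_\vs:\abs{a(p)}<\eta,\ \text{the phase of $p$ lies in $V$}\}.
\end{equation}
Points of $Y$ have $b>0$. Points of $\Sigma_\vs$ with $\abs a\leq\delta$ and phase on one of the translated paths have $b<0$. By Proposition~\ref{prop:main}, $Y$ has no free points. The union $\layer$ of the orbits through $Y$ is open, and it is filled by Proposition~\ref{prop:filled}.

(b) By compactness of $\torus$, there are $\delta\leq\kappa$ and $N$ with the following property. For both signs $\sigma$ and both signs $\vs$, every phase is enclosed by a path shorter than $Nr$ on which $\sigma\Delta_\vs<-\delta$. Suppose that $p\in\Sigma_\vs$ is free and has $\abs{a(p)}<\eta$. Apply Proposition~\ref{prop:main} to the path for which $\sigma$ is the sign of $b(p)$. It gives a point $p'$ with $\sigma b(p')>0$, whereas \eqref{eq:ab} gives $\sigma b(p')<0$. So $Y:=\Sigma\cap\{\abs a<\eta\}$ has no free points.

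By Lemma~\ref{lem:passage}, there is an open neighbourhood $\N'$ of $\T$ in which every point either lies on a whisker or has its exit in $Y$. The union of the orbits through $Y\cup\N'$ has no free points, and so it is filled.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:melnikov}]
The functions $M_\pm$ have zero mean, so they change sign. By \eqref{eq:Delta}, $\Delta_\pm/\epsilon\to M_\pm$ uniformly, and locally uniformly in $f$. In (P) and in the preceding proof, we may therefore take $\kappa=\kappa_0\epsilon$ and $\delta=\delta_0\epsilon$ with $\delta_0\leq1$. The constants $\kappa_0,\delta_0,r,\ell,N$ and the ball $V$ are then independent of small $\epsilon$ and of small changes of $f$. In the percolating case $V$ is replaced by $\torus$.

Since $\epsilon\log(1/\epsilon)$ is bounded, \eqref{eq:eta} gives $\eta\geq c\,\epsilon$. The flux of volume through $\Sigma$ is $dE\,d\theta$. The passages that end in $Y$ are disjoint except for their endpoints, and each lasts at least $\tau_\delta\geq\log(1/\epsilon)$. Hence
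\begin{equation}\label{eq:volume}
\operatorname{vol}\layer\geq 2\eta\,\operatorname{vol}(V)\log(1/\epsilon),
\end{equation}
which is the claimed bound.
\end{proof}

\subsection{Folds from double zeros}

\begin{lemma}\label{lem:fold}
Let $h$ be $C^1$ near $\theta$, with $h(\theta)=0$ and $\nabla h(\theta)\neq0$. Suppose that $h(\theta+t\omega)>0$ for all small $t\neq0$. Then there is a point with $h<0$ that is enclosed by $\{h>0\}$. In particular $h$ folds, and so does $-h$.
\end{lemma}

\begin{proof}
Choose a vector $v$ such that $v\cdot\nabla h>0$ near $\theta$. Fix a small $t_0>0$, and then a much smaller $\zeta>0$. The polygonal path through
\[
\theta-\zeta v-t_0\omega,\quad \theta+\zeta v-t_0\omega,\quad \theta+\zeta v+t_0\omega,\quad \theta-\zeta v+t_0\omega
\]
lies in $\{h>0\}$. It encloses $\theta-\zeta v$, where $h<0$.
\end{proof}

\begin{proof}[Verification of Example~\ref{ex:arnold}]
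The formula for $M_\pm$ follows from $1-\cos\phi^0_\pm(t)=2/\cosh^2t$ and
\begin{equation}\label{eq:integral}
\int_{-\infty}^\infty\frac{\cos\nu t}{\cosh^2t}\,dt=\frac{\pi\nu}{\sinh(\pi\nu/2)}.
\end{equation}

Let $d\geq3$. After a translation, $M_\pm=\sum_j\abs{m_j}\cos\theta_j$. By the assumed inequalities, this is positive on the connected grid formed by the coordinate lines through the points of $2\pi\Z^d$. So $\{M_\pm>0\}$ has a component that is invariant under $2\pi\Z^d$. By minimality, every half-line in the direction $\omega$ or $-\omega$ meets this component, which thus encloses every point. Translation by $(\pi,\dots,\pi)$ gives the same for $\{M_\pm<0\}$.

Let $d=2$, and label the frequencies so that $\omega_1^2>\omega_2^2$. The hypothesis means that
\[
S^2:=\frac{\omega_1^2m_1^2-\omega_2^2m_2^2}{\omega_1^2-\omega_2^2}\quad\text{satisfies}\quad 0<S^2<m_1^2<m_2^2.
\]
Take $\theta$ with $m_1\sin\theta_1=-m_2\sin\theta_2=S$. The signs of the cosines can be chosen so that $\mathcal{D}M_\pm(\theta)=0$. At this point $M_\pm=0$, $\nabla M_\pm\neq0$, and $\mathcal{D}^2M_\pm=(\omega_2^2-\omega_1^2)S\neq0$. Lemma~\ref{lem:fold} applies to $M_\pm$ or to $-M_\pm$.
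\end{proof}

\subsection{The second swing}
Write $M:=M_+$. For $\vartheta\in\torus$, define on the set $\{M>0\}$ the function
\[
G_\vartheta(\theta):=M(\theta)+M\bigl(\theta+\vartheta-\omega\log M(\theta)\bigr).
\]
It describes the splitting after two swings.

\begin{lemma}\label{lem:generic}
For an open and dense set of $f\in\mathfrak{F}$, there is $\vartheta\in\torus$ such that a point of $\{G_\vartheta<0\}$ is enclosed by $\{G_\vartheta>0\}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
The conditions $M_\pm\not\equiv0$ are open and dense. Let $f$ satisfy them and the conclusion of Lemma~\ref{lem:generic}, with the point $\theta_*$ and the path $\beta$. There are $\kappa_1>0$, a ball $V\ni\theta_*$, and a ball $\Theta\subset\torus$ such that, for all $\vartheta\in\Theta$ and $\theta\in V$,
\[
\begin{aligned}
&M>\kappa_1\quad\text{and}\quad G_\vartheta<-\kappa_1&&\text{at }\theta,\\
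&M>\kappa_1\quad\text{and}\quad G_\vartheta>\kappa_1&&\text{on }\beta+(\theta-\theta_*).
\end{aligned}
\]
We can arrange that this remains true for all forcings near $f$. Let $\mathcal{P}$ be the set of $\epsilon<\epsilon_1$ with
\[
\vartheta(\epsilon):=\omega\log(32/\epsilon)\in\Theta\pmod{2\pi},
\]
where $\epsilon_1$ is small. This set is open, and it has positive logarithmic density by Weyl's equidistribution theorem.

Put $\delta=\delta_0\epsilon$. Consider a point of $\Sigma_+$ with $\abs a\leq\delta$ and with phase $\theta$ satisfying $M(\theta)>\kappa_1$. There
\[
b/\epsilon=M(\theta)+\order{\delta_0}+o(1),
\]
which is positive if $\delta_0$ and $\epsilon$ are small. By Lemma~\ref{lem:passage}, the orbit returns to $\Sigma_+$ after the time
\[
\tau=\log(32/\epsilon)-\log M(\theta)+\order{\delta_0}+o(1).
\]
At the return, $a/\epsilon=M(\theta)+\order{\delta_0}+o(1)$. By \eqref{eq:ab}, the new value of $b$ is
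\[
\epsilon\bigl[G_{\vartheta(\epsilon)}(\theta)+\order{\delta_0}+o(1)\bigr].
\]

Choose $\delta_0$, and then $\epsilon_1$, small enough. For $\epsilon\in\mathcal{P}$, a free point of the set $Y$ in \eqref{eq:Y}, with $\vs=+$, would have the itinerary $(+,-)$. A free point of $\Sigma_+$ with $\abs a\leq\delta$ and phase on a translated path has the itinerary $(+,+)$. By Proposition~\ref{prop:main}, $Y$ has no free points. Proposition~\ref{prop:filled} and the estimate \eqref{eq:volume} finish the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:generic}]
The condition is open. To prove that it is dense, start from any $f$ with $M\not\equiv0$. We first find a zero of even order along the flow, and then perturb $f$ to make the gradient at this zero nonzero.

Choose $\theta^1$ and $\theta^2$ with $M(\theta^1)>0>M(\theta^2)$, and put
\[
m(t):=M(\theta^1+t\omega),\qquad n(t):=M(\theta^2+t\omega).
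\]
Let $I_1$ and $I_2$ be the components of $\{m>0\}$ and $\{n<0\}$ that contain $0$. They are bounded, by minimality. Consider the function
\[
T(t,t'):=t'-t+\log m(t)
\]
on the set of $(t,t')\in I_1\times\overline{I_2}$ with $m(t)+n(t')\leq0$. This set is nonempty, because $m$ tends to zero at the ends of $I_1$. For the same reason, $T\to-\infty$ there. So $T$ attains a maximum $T_*$ at some point $(t_0,t_0')$.

Since $n(t_0')\leq-m(t_0)<0$, the point $t_0'$ is interior to $I_2$. Since $T$ increases with $t'$, we must have $m(t_0)+n(t_0')=0$. Set $\vartheta:=\theta^2-\theta^1+T_*\omega$ and
\[
h(t):=G_\vartheta(\theta^1+t\omega)=m(t)+n\bigl(t+T_*-\log m(t)\bigr).
\]
Then $h(t_0)=0$. Moreover, $h\geq0$ near $t_0$. Indeed, if $h(t)<0$ for some $t$ near $t_0$, we could take $t'$ slightly larger than $t+T_*-\log m(t)$ and obtain $T(t,t')>T_*$.

The function $h$ is analytic on $I_1$. It is not identically zero, since near the ends of $I_1$ the argument of $n$ tends to infinity while $m\to0$, and $n$ does not tend to zero. Hence $t_0$ is a zero of finite even order $2k$.

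Put $\theta:=\theta^1+t_0\omega$ and $\theta':=\theta^2+t_0'\omega$. These points are distinct on $\torus$, because $M$ has opposite signs at them. We have
\begin{equation}\label{eq:gradient}
\nabla G_\vartheta(\theta)=\nabla M(\theta)+\nabla M(\theta')-\frac{\mathcal{D}M(\theta')}{M(\theta)}\,\nabla M(\theta).
\end{equation}
If this is nonzero, Lemma~\ref{lem:fold} completes the proof.

Otherwise, take a nonzero vector $v\in\omega^\perp$. This is where $d\geq2$ is used. Choose a trigonometric polynomial $P$ of zero mean such that
\[
\mathcal{D}^jP(\theta)=\mathcal{D}^jP(\theta')=0\quad(0\leq j\leq2k),\qquad \nabla P(\theta)=0,\qquad\nabla P(\theta')=v.
\]
This is possible because the mean and finite jets at two distinct points can be prescribed independently. By \eqref{eq:integral}, $P$ is the Melnikov function of $(1-\cos\phi)Q(\psi)$ for a trigonometric polynomial $Q$.

Adding $\zeta(1-\cos\phi)Q$ to $f$ leaves the $2k$-jet of $h$ at $t_0$ unchanged, and changes \eqref{eq:gradient} by $\zeta v$. For every small $\zeta\neq0$, Lemma~\ref{lem:fold} now applies.
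\end{proof}

\section{Diffusion in the Filled Layer}\label{sec:diffusion}

\begin{proof}[Proof of Theorem~\ref{thm:diffusion}]
The existence of a nondegenerate local extremum of $L_+$ is an open condition. It is also dense. By \eqref{eq:integral}, we can add to $L_+$ any small combination of the functions $\cos\theta_j$ and $\sin\theta_j$, and by Sard's theorem almost every such combination makes $L_+$ a Morse function.

By \eqref{eq:J}, for small $\epsilon$ the map $J_+$ has a zero at which the splitting matrix $\de J_+$ is invertible and $\omega\cdot(\de J_+)\omega\neq0$. Near this zero, $J_+$ is a local diffeomorphism, and $\Delta_+=-\omega\cdot J_+$. Hence the set of jumps
\[
\{J_+(\theta):\Delta_+(\theta)=0,\ \omega\cdot\nabla\Delta_+(\theta)\neq0\}
\]
contains a ball $B$ around the origin of $\omega^\perp$.

For a nonempty open set $\U\subset\widehat\layer$, define
\[
C^{s}(\U):=\{w\in\omega^\perp:\U\cap\W^{s}(\T_w)\neq\emptyset\},
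\]
and define $C^u(\U)$ in the same way with unstable whiskers. These sets are nonempty because $\layer$ is filled. They are open because translations of $A$ by vectors of $\omega^\perp$ commute with the flow.

By Lemma~\ref{lem:inclination}(ii), the closure of $C^s(\U)$ is mapped into itself by the translations in $B$. It is therefore all of $\omega^\perp$. Reversing time, $C^u(\U)$ is dense as well.

Given two nonempty open sets $\U_1,\U_2\subset\widehat\layer$, we can thus choose $w\in C^s(\U_1)\cap C^u(\U_2)$. By Lemma~\ref{lem:inclination}(i), the forward orbit of $\U_1$ meets $\U_2$. This is topological transitivity. By Baire's theorem, a residual set of points have dense forward orbits.

Finally, let $\U$ run through a countable base of $\widehat\layer$. Baire's theorem gives a $w$ that belongs to all the sets $C^s(\U)$ and $C^u(\U)$. Both whiskers of this $\T_w$ are dense in $\widehat\layer$. Translations by $\omega^\perp$ preserve $\widehat\layer$ and act transitively on the tori in $\E$, so the same is true for every one of them.
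\end{proof}

\end{document}
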